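# Addition and solvable regular languages have linear-size ACC⁰ circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two $n$-bit integers can be added in constant depth with $O(n)$ AND, OR, NOT and $\mathrm{MOD}_m$ gates, for any fixed $m\ge2$. This removes the inverse-Ackermann-type factor from the bound of Chandra, Fortune and Lipton. For every prime $p$, it follows that every regular language in $\mathrm{AC}^0[p]$ has $\mathrm{AC}^0[p]$ circuits of linear size. This refutes the two-variable form of Straubing's conjecture for first-order logic with modular quantifiers. We also obtain constant-round secure bit-decomposition with linearly many multiplications, and a superlinear gate lower bound for monotone carry circuits.

## 1. Introduction

Gates have unbounded fan-in, and **size means the number of gates**. Put $\lambda_2(n)=\log n$ and $\lambda_3(n)=\log\log n$. Let $\lambda_{k+2}(n)$ be the number of iterations of $\lambda_k$ needed to bring $n$ down to at most $1$. Thus $\lambda_4=\log^*$, and every $\lambda_k$ tends to infinity.

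### Previous results

**Addition.** For every $k$, Chandra, Fortune and Lipton [CFL85] built constant-depth adders with $O(n\lambda_k(n))$ wires. They also proved that $O(n)$ wires do not suffice [CFL83]. Whether $O(n)$ *gates* suffice is a long-standing question; see [Ko, Open Problem 23] and the history in [Pa]. It is usually posed for AND, OR and NOT gates. To my knowledge, $O(n\lambda_k(n))$ was also the best bound when modular gates are allowed.

**Regular languages.** Koucký [Ko] extended the almost linear bound to the regular languages known to lie in $\mathrm{ACC}^0$. Koucký, Pudlák and Thérien [KPT] determined which regular languages with a neutral letter have $\mathrm{ACC}^0$ circuits with $O(n)$ wires. The corresponding question for gates remained open.

**The two-variable conjecture.** Linear-size $\mathrm{ACC}^0$ coincides with $(\mathrm{FO+MOD})^2[\mathrm{Arb}]$, that is, two-variable first-order logic with modular quantifiers and arbitrary numerical predicates [KLPT; TT, §6]. The two-variable form of Straubing's conjecture predicts that, for regular languages with a neutral letter, arbitrary predicates are no more useful than the order $<$. It would imply that
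$$U=\{a,b,c\}^*\,a\,c^*a\,\{a,b,c\}^*$$
needs $\mathrm{ACC}^0$ circuits of superlinear size; see [ST] and [TT, §6]. The same would then hold for addition, since $U$ reduces to computing carries.

### New results

**Theorem 1.** There is an absolute constant $d$ such that, for every $m\ge2$, two $n$-bit integers can be added by a depth-$d$ circuit with $O_m(n)$ AND, OR, NOT and $\mathrm{MOD}_m$ gates.

This size is optimal, since there are $n+1$ outputs.

Let $L\subseteq\Sigma^*$ be regular with syntactic morphism $\eta$. Choose $r\ge1$ with $\eta(\Sigma^r)=\eta(\Sigma^{2r})$. This set is the *stable semigroup* of $L$. Call $L$ *$m$-solvable* if every group in its stable semigroup is solvable and has order dividing a power of $m$. Star-free languages, including $U$, are $m$-solvable for every $m$.

**Theorem 2.**

1. For $m\ge2$, every $m$-solvable regular language has $\mathrm{AC}^0[m]$ circuits of size $O(n)$.
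2. For prime $p$, every regular language in $\mathrm{AC}^0[p]$ has $\mathrm{AC}^0[p]$ circuits of size $O(n)$.
3. Unless $\mathrm{ACC}^0=\mathrm{NC}^1$, every regular language in $\mathrm{ACC}^0$ has $\mathrm{ACC}^0$ circuits of size $O(n)$.

**Corollary 3.** The two-variable conjecture for $\mathrm{FO+MOD}$ is false. The language $U$ is definable in $(\mathrm{FO+MOD}_m)^2[\mathrm{Arb}]$ for every $m\ge2$, but not in $(\mathrm{FO+MOD})^2[<]$.

Our construction relies on cancellation. Monotone circuits cannot match it.

**Theorem 4.** For fixed $d\ge1$, a depth-$d$ circuit of AND and OR gates without negations that computes all $n$ carries has $\Omega(n\lambda_{d+1}(n))$ gates.

Section 7 gives the application to secure computation. The case between Theorems 1 and 4, with negations but no modular gates, is **not** settled here.

### The idea

Part of our construction resembles the work of Göller and Manuel [GM]. They show that, when only gates are counted, a sparse marked part of the input can be located by a few hard-wired wide gates. Its address is recovered in pieces, and all further work is done on short strings. Their lower bound also identifies the obstacle for addition: finding the value of the last marked letter of a block takes linearly many AND/OR gates.

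We select one small sub-block of each block and compress it out with hard-wired gates, again splitting its address. Masking the input costs $\Theta(n)$ gates for each scale of blocks, and the number of scales is unbounded. The new step is to **add the masks of all scales and multiply only once**. The input is first encoded so that all unwanted cross terms cancel.

The use of parity checks to serve several requests at once is related to Uhlig's mass production [Uh], to batch codes [IKOS], and to Brockett and Dobkin's rectangular matrix multiplication [BD].

## 2. Programs and parameters

A *program* over a field $\mathbb F$ is a circuit with three kinds of operations:

- an affine form with fixed coefficients and any number of terms;
- the product of two values;
- the AND or OR of any number of values that lie in $\{0,1\}$.

Its size is the number of operations. Negation is the affine form $1-z$.

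Let $p$ be a prime dividing $m$. A program over $\mathbb F_p$ becomes a circuit with $\mathrm{MOD}_m$ gates as follows. Store a value $z$ as the $p$ bits $[z=t]$, for $t\in\mathbb F_p$. Each bit of an affine form in $z_1,z_2,\dots$ is then a test of whether a weighted sum of the bits $[z_i=t]$ and the constant $1$ vanishes modulo $p$. After the weights are multiplied by $m/p$, this is one $\mathrm{MOD}_m$ gate. The weights are realized by keeping $m$ copies of each bit. The other operations take $O_m(1)$ gates each. So a constant-depth program of size $O(n)$ on $O(n)$ inputs gives a constant-depth circuit of size $O_m(n)$.

Write $[t]=\{1,\dots,t\}$. For $k\ge1$ define
$$Q_k=\{(j,c):j\in[k],\ c\in[j^2]\},\qquad B_k=[2^k]^{Q_k},$$
$$D_k=|B_k|,\qquad s_k=D_1\cdots D_k,\qquad \tau_k=(k!)^2,$$
and put $s_0=1$. Since $k^3/3\le|Q_k|\le k^3$, we have
$$k\le\log_2D_k\le k^4,\qquad \log_2s_{k-1}\ge (k-1)^5/15 .$$
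Consequently
$$\sum_k\frac1{D_k}<\infty,\qquad \sum_k\frac1{\sqrt{s_k}}<\infty,\qquad \sum_k\frac{\tau_kD_k}{s_{k-1}}<\infty. \tag{1}$$
We make no attempt to optimize constants.

The forest $\mathcal F_K$ has one tree for each
$$\alpha=(\alpha_1,\dots,\alpha_K)\in[1^2]\times\dots\times[K^2].$$
Its leaves are the tuples $(\alpha;\beta_1,\dots,\beta_K)$ with $\beta_k\in B_k$. There are $N_K=\tau_Ks_K$ of them.

A node of level $k$ is a tuple $v=(\alpha;\beta_{k+1},\dots,\beta_K)$, and it has $s_k$ leaves below it. For $k\ge1$, its children are indexed by $u=\beta_k\in B_k$. We write a leaf below $v$ as $(v,u,t)$, where $t=(\beta_1,\dots,\beta_{k-1})$ is its position inside the child $u$.

## 3. Selecting at all scales at once

A *selection* $\sigma$ assigns to each internal node $v$ a vector $\sigma(v,\cdot)$ of zeros and ones, indexed by its children, with at most one $1$. For a function $x$ from the leaves to $\mathbb F$, define
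$$(R_\sigma x)(v,t)=\sum_u\sigma(v,u)\,x(v,u,t).$$
Thus $R_\sigma$ lets every internal node *read* a copy of its selected child.

The transpose lets every internal node *write* a vector into its selected child. If the leaf $i$ equals $(v_k,u_k,t_k)$ with $v_k$ of level $k$, then
$$(R_\sigma^{\mathsf T}w)(i)=\sum_{k=1}^K\sigma(v_k,u_k)\,w(v_k,t_k).$$

**Lemma 5.** Over any field, the maps $(\sigma,x)\mapsto R_\sigma x$ and $(\sigma,w)\mapsto R_\sigma^{\mathsf T}w$ on $\mathcal F_K$ have programs of size $O(N_K)$ and depth $O(1)$ that use only affine forms and products. The constants do not depend on $K$.

**Proof.**

*Step 1: split the addresses.* For a tree $\alpha$, put
$$I_k(\alpha)=\{(j,\alpha_j):j\le k\}\subseteq Q_k.$$
Let $v$ be a node of level $k$ in the tree $\alpha$. Split each $u\in B_k$ as $(u',u'')$, where $u'$ is its restriction to $I_k(\alpha)$ and $u''$ is the rest. Define
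$$\sigma'(v,u')=\sum_{u''}\sigma(v,(u',u'')),\qquad \sigma''(v,u'')=\sum_{u'}\sigma(v,(u',u'')).$$
At most one child is selected, so $\sigma(v,u)=\sigma'(v,u')\,\sigma''(v,u'')$. Therefore
$$(R_\sigma x)(v,t)=\sum_{u''}\sigma''(v,u'')\,z(v,u'',t), \tag{2}$$
where
$$z(v,u'',t)=\sum_{u'}\sigma'(v,u')\,x(v,(u',u''),t).$$
Since $u'$ takes $2^{k^2}$ values, level $k$ has $N_K/2^{k^2}$ values $z$. So (2) costs $O(N_K)$ operations over all levels. It remains to compute $z$.

*Step 2: encode the data.* Regard a leaf as a point of a grid with coordinates $\alpha_j$ for $j\le K$, and $\beta_k(i)$ for $k\le K$ and $i\in Q_k$. Add the value $0$ to the range of every coordinate. The enlarged grid $\Omega$ satisfies
$$|\Omega|=N_K\prod_{k\le K}(1+k^{-2})(1+2^{-k})^{|Q_k|}=O(N_K),$$
because $\sum k^{-2}$ and $\sum k^32^{-k}$ converge.

If $\omega\in\Omega$ has $Z$ as its set of zero coordinates, put
$$X(\omega)=(-1)^{|Z|}\sum_i x(i),$$
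where the sum runs over the leaves $i$ that agree with $\omega$ outside $Z$. Each $X(\omega)$ is one linear form in $x$, and $X=x$ on the leaves. On any axis-parallel line of $\Omega$, the value at coordinate $0$ is minus the sum of the other values. So $X$ sums to zero along every such line.

A *box* is a subset of $\Omega$ in which some coordinates are fixed and the others, called *free*, run over their enlarged ranges. Summing first along one free coordinate gives the following rule.

> **Cancellation.** If $f$ is a function on a box $H$ that does not depend on some free coordinate, then $\sum_{\omega\in H}f(\omega)X(\omega)=0$.

*Step 3: multiply by one mask.* For $j\le K$ and $c\in[j^2]$, define $f_{j,c}$ on $\Omega$ as follows. Given $\omega=(\alpha;\beta_1,\dots,\beta_K)$, let $\gamma$ be $\alpha$ with its $j$-th entry replaced by $c$. Put
$$f_{j,c}(\omega)=\sigma'\big((\gamma;\beta_{j+1},\dots,\beta_K),\ \beta_j|_{I_j(\gamma)}\big).$$
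If $\gamma$ has a zero entry, set $f_{j,c}(\omega)=0$ instead. Do the same if one of $\beta_{j+1},\dots,\beta_K$ or $\beta_j|_{I_j(\gamma)}$ has a zero entry. Note that $f_{j,c}$ depends neither on $\alpha_j$ nor on $\beta_1,\dots,\beta_{j-1}$.

Let $\mu=\sum_{j,c}f_{j,c}$. For each fixed $\omega$, the value $\mu(\omega)$ is one linear form in $\sigma$. Compute the $|\Omega|$ products $\mu(\omega)X(\omega)$.

*Step 4: sum over boxes.* Fix a node $v=(a;b_{k+1},\dots,b_K)$ of level $k\ge1$, together with $u''$ and $t$. Let $H$ be the box whose free coordinates are
$$\alpha_1,\dots,\alpha_{k-1}\qquad\text{and}\qquad\beta_k(i)\ \text{ for } i\in I_k(a).$$
The other coordinates are fixed as follows:

- $\alpha_j=a_j$ for $j\ge k$, and $\beta_j=b_j$ for $j>k$;
- $\beta_k$ equals $u''$ outside $I_k(a)$;
- $(\beta_1,\dots,\beta_{k-1})=t$.

We claim that
$$\sum_{\omega\in H}\mu(\omega)X(\omega)=z(v,u'',t). \tag{3}$$
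Consider the contribution of each $f_{j,c}$.

If $j<k$, then $f_{j,c}$ does not depend on the free coordinate $\alpha_j$, so it contributes $0$.

If $j>k$, then $f_{j,c}$ does not depend on $\beta_k$, which contains a free coordinate. It also contributes $0$.

If $j=k$, cut $H$ into smaller boxes by fixing $\alpha_1,\dots,\alpha_{k-1}$. On each smaller box, the tuple
$$\gamma=(\alpha_1,\dots,\alpha_{k-1},c,a_{k+1},\dots,a_K)$$
is fixed. There are three cases.

- If $\gamma$ has a zero entry, then $f_{k,c}$ vanishes on this box.
- If $\gamma$ has no zero entry and $\gamma\ne a$, then $\gamma_h\ne a_h$ for some $h\le k$. Hence $(h,a_h)\in I_k(a)\setminus I_k(\gamma)$. On this box $f_{k,c}$ does not depend on the free coordinate $\beta_k(h,a_h)$, so the contribution is $0$.
- If $\gamma=a$, then $c=a_k$ and $\alpha=a$, so this case occurs exactly once. The box is parametrized by $u'=\beta_k|_{I_k(a)}$. Points where $u'$ has a zero entry contribute nothing. The remaining points are leaves, and each contributes $\sigma'(v,u')\,x(v,(u',u''),t)$.

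This proves (3). Each value $z$ is therefore one fixed linear form in the products of Step 3, and the program for reading is complete.

*Step 5: transpose.* We have obtained a factorization
$$R_\sigma=A_3\,\Delta_2(\sigma)\,A_2\,\Delta_1(\sigma)\,A_1 .$$
Here $A_1$ is the encoding, $A_2$ takes the box sums, and $A_3$ takes the sums in (2). These are fixed matrices with $O(N_K)$ rows and columns. The matrices $\Delta_1,\Delta_2$ are diagonal. Their entries are values of $\mu$ and $\sigma''$, which are linear forms in $\sigma$. Hence
$$R_\sigma^{\mathsf T}=A_1^{\mathsf T}\,\Delta_1(\sigma)\,A_2^{\mathsf T}\,\Delta_2(\sigma)\,A_3^{\mathsf T}$$
has a program with the same bounds. ∎

## 4. Addition

The problem **Fill** has as input bits $e_i$ and $x_i$ with $x_i\le e_i$, for $i\in[n]$. Position $i$ is *marked* if $e_i=1$. The output $y_i$ equals $x_j$ for the last marked position $j\le i$, and equals $0$ if there is none.

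**Proposition 6.** Over any field, Fill has programs of size $O(n)$ and depth $O(1)$.

**Proof.** Assume $n\ge N_1=2$, and let $K$ be maximal with $N_K\le n$. Pad the input with unmarked positions to a length $N\le2n$ divisible by $N_K$.

Take $N/N_K$ disjoint copies of $\mathcal F_K$. Fix an order on their trees and on each set $B_k$, and identify the leaves from left to right with the input positions. Lemma 5 will be applied to each copy separately.

Add a root whose children are the roots of all the trees. By the maximality of $K$, its number of children is
$$D=N/s_K\le2\tau_{K+1}D_{K+1}.$$
Call a node *occupied* if it has a marked leaf below it. The program has six stages, each of constant depth. Their size bounds follow from (1).

**Stage 1.** For each non-root node $v$, compute with one OR the bit $e(v)$ that says whether $v$ is occupied. There are $\sum_kN/s_k=O(N)$ nodes.

**Stage 2.** For each node of level $1,\dots,K$, compute the indicator vectors $\sigma_{\rm first}$ and $\sigma_{\rm last}$ of its first and last occupied child. Both are zero if the node is unoccupied. This takes $O(1)$ operations per child.

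**Stage 3.** Use Lemma 5 to read $e$ under $\sigma_{\rm first}$, and to read $e$ and $x$ under $\sigma_{\rm last}$. A node $v$ of level $k\in[K]$ obtains vectors $e'$, $e''$ and $x''$ respectively, each of length $s_{k-1}$. Compute
$$\pi(v,t)=e'(t)\wedge\bigwedge_{t'<t}\neg e'(t'),\qquad
\mathrm{last}(v)=\sum_t\Big(x''(t)\wedge\bigwedge_{t'>t}\neg e''(t')\Big).$$
Then $\sigma_{\rm first}(v,u)\,\pi(v,t)=1$ exactly when $(v,u,t)$ is the first marked leaf of $v$. The bit $\mathrm{last}(v)$ is the value of $x$ at the last marked leaf of $v$, or $0$ if $v$ is unoccupied. For a leaf $i$, put $\mathrm{last}(i)=x_i$.

Each node of level $k$ costs $O(s_{k-1})$ operations, for a total of $O(\sum_kN/D_k)=O(N)$.

**Stage 4.** For each non-root node $v$, compute
$$\mathrm{in}(v)=\sum_{v'<v}\Big(\mathrm{last}(v')\wedge\bigwedge_{v'<v''<v}\neg e(v'')\Big),$$
where $v'$ and $v''$ range over the siblings of $v$. This equals $\mathrm{last}(v')$ for the nearest occupied left sibling $v'$, or $0$ if there is none.

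A parent of level $k\le K$ accounts for $O(D_k^2)$ operations, for a total of $O(N\sum_kD_k/s_{k-1})=O(N)$. The root accounts for $O(D^2)$ operations, and
$$D^2=ND/s_K\le 2N\tau_{K+1}D_{K+1}/s_K=O(N).$$

**Stage 5.** Put $w(v,t)=\mathrm{in}(v)\,\pi(v,t)$. Use the writing part of Lemma 5 to compute
$$d_i=\mathrm{in}(i)\,e_i+(R_{\sigma_{\rm first}}^{\mathsf T}w)(i).$$
Thus $d_i$ is the sum of $\mathrm{in}(v)$ over all non-root nodes $v$ whose first marked leaf is $i$.

If $i$ is unmarked, this sum is empty. If $i$ is the first marked position, all its terms vanish.

Otherwise, let $j$ be the marked position preceding $i$. Among the children of the lowest common ancestor of $i$ and $j$, let $v$ be the one containing $i$. The nodes whose first marked leaf is $i$ are exactly those on the path from $i$ to $v$. Those strictly below $v$ have no occupied left sibling. The nearest occupied left sibling of $v$ has $j$ as its last marked leaf. Hence $d_i=x_j$.

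**Stage 6.** Output the linear forms $\sum_{j\le i}(x_j-d_j)$. Unmarked positions contribute $0$, and the remaining terms telescope to $y_i$. ∎

**Proof of Theorem 1.** Let the summands have bits $a_i$ and $b_i$, least significant first. Put $e_i=[a_i=b_i]$ and $x_i=a_i\wedge b_i$. Then the output $y_i$ of Fill is the carry out of position $i$. With $y_0=0$, the bits of the sum are $a_i\oplus b_i\oplus y_{i-1}$ for $i\in[n]$, followed by $y_n$. Apply Proposition 6 over $\mathbb F_p$ for a prime $p\mid m$, and convert the program as in Section 2. ∎

## 5. Regular languages and logic

We use the Krohn–Rhodes theorem [KR] in the following form.

> For a finite semigroup $S$, the product of a sequence of elements of $S$ is a function of the final state of a fixed finite cascade of automata. Each component is either a flip-flop or a simple group that divides a subgroup of $S$ and acts on itself by multiplication.

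A flip-flop has states $0,1$ and inputs "set to 0", "set to 1" and "keep". In a cascade, the input of a component at time $i$ is a fixed function of the $i$-th input element and the states of the earlier components just before time $i$.

**Proof of Theorem 2.** For part 1, let $S=\eta(\Sigma^r)$ be the stable semigroup. Cut the input into blocks of length $r$ and a shorter remainder. The image of each block in $S$ takes $O(1)$ gates to compute.

Process the components of the cascade for $S$ in order, computing the states of each component at all times. Once the earlier components are done, the inputs of the next one take $O(1)$ gates per time step. There are two kinds of component.

- The states of a flip-flop form an instance of Fill, with one extra marked position for the initial state.
- By $m$-solvability, a group component is $\mathbb Z_p$ for a prime $p\mid m$. Each of its states is a prefix sum, hence one affine form over $\mathbb F_p$.

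So each of the constantly many components costs $O(n)$ gates and constant depth. The final state and the remainder determine membership in $L$.

For parts 2 and 3 we use the standard reduction of [BCST]. Let $G$ be a group in $S$. Every element of $G$ is the image of a word of length $r$. Any two elements of $G$ are distinguished by membership in $L$ in some fixed context. Hence the word problem of $G$ is a fixed Boolean combination of projections of $L$.

Suppose $L\in\mathrm{AC}^0[p]$. Counting modulo a prime $q\ne p$ is not in $\mathrm{AC}^0[p]$ [Sm], so $G$ has no element of order $q$. Thus every such $G$ is a $p$-group, and $L$ is $p$-solvable.

Suppose $L\in\mathrm{ACC}^0$ and $\mathrm{ACC}^0\ne\mathrm{NC}^1$. The word problem of a nonsolvable group is $\mathrm{NC}^1$-complete [Ba], so every such $G$ is solvable. Hence $L$ is $m$-solvable for some $m\ge2$.

In both cases, part 1 applies. ∎

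**Proof of Corollary 3.** By Theorem 2, $U$ has linear-size $\mathrm{AC}^0[m]$ circuits. We recall the translation into two-variable logic from [KLPT].

Partition the gates into constantly many classes, each containing at most $n$ gates of one depth and one type. Index each class by input positions. The wires between two classes then form a numerical predicate $W(y,x)$.

By induction on depth, each class has a two-variable formula $\varphi(x)$ saying that its $x$-th gate outputs $1$. At the inputs this is a letter predicate. At a gate it is a Boolean combination of ordinary and modular quantifications over $y$ of the formulas $W(y,x)\wedge\psi(y)$ and $W(y,x)\wedge\neg\psi(y)$. Here $\psi$ is the formula of an earlier class with its two variables exchanged. A unary numerical predicate identifies the output gate. So $U\in(\mathrm{FO+MOD}_m)^2[\mathrm{Arb}]$.

The negative statement is known, and we include the short verification. Straubing and Thérien [ST] prove that a language in $(\mathrm{FO+MOD})^2[<]$ has its syntactic monoid in $\mathbf{DA}*\mathbf G_{\rm sol}$. Here $\mathbf{DA}$ is defined by the identity $(xy)^\omega x(xy)^\omega=(xy)^\omega$.

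In a semidirect product $M\rtimes G$ with $M\in\mathbf{DA}$ and $G$ a group, all idempotents lie in $M\times\{1\}$. They therefore generate a monoid in $\mathbf{DA}$, and this property passes to divisors.

In the syntactic monoid of $U$, the elements $b$, $ab$ and $ba$ are idempotent, and $(ab)(ba)=a$. So the idempotents generate the whole monoid. But $(ab)\,a\,(ab)=0\ne ab$, so this monoid is not in $\mathbf{DA}$. Hence $U\notin(\mathrm{FO+MOD})^2[<]$. Since $c$ is a neutral letter of $U$, the conjecture fails. ∎

## 6. Monotone circuits need superlinear size

Following [GM], say that a gate *separates* a pair of inputs if it outputs $1$ on the first and $0$ on the second. We trace paths of separating gates, as in [KW], and reduce to the following result of Alon and Schieber [AS, §2.2].

> Fix $k\ge2$. If every interval of $[n]$ is a union of at most $k$ members of a family $\mathcal C$ of subsets of $[n]$, then $|\mathcal C|=\Omega(n\lambda_k(n))$.

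**Proof of Theorem 4.** For an interval $I=[l,r]$, define inputs $P_I$ and $M_I$ by their bit pairs $a_ib_i$:

| | $i=l$ | $l<i\le r$ | $i\notin I$ |
|---|---|---|---|
| $P_I$ | 11 | 10 | 00 |
| $M_I$ | 00 | 10 | 11 |

On $P_I$, the carry $y_i$ is $1$ exactly for $i\in I$. On $M_I$, it is $0$ exactly for $i\in I$. If $I$ and $J$ are disjoint, then $P_I\le M_J$ bitwise.

For a gate or input variable $g$, put
$$\mathcal A(g)=\{I:g(P_I)=1\},\qquad \mathcal B(g)=\{I:g(M_I)=0\}.$$
By monotonicity, every member of $\mathcal A(g)$ meets every member of $\mathcal B(g)$. When both families are nonempty, define
$$C(g)=\Big(\bigcap_{I\in\mathcal A(g)}I\Big)\cup\Big(\bigcap_{I\in\mathcal B(g)}I\Big).$$

Fix $I=[l,r]$. The output $y_r$ separates $(P_I,M_I)$. An AND or OR gate that separates a pair has a predecessor that separates it. We thus obtain a path $g_0=y_r,g_1,\dots,g_h$ with $h\le d$, whose members all separate $(P_I,M_I)$ and which ends at an input variable. That variable belongs to position $l$, the only position where $P_I$ exceeds $M_I$.

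Since $I\in\mathcal A(g_j)\cap\mathcal B(g_j)$, each $C(g_j)$ is contained in $I$. We claim that these sets cover $I$.

Every member of $\mathcal A(g_0)$ contains $r$, and every member of $\mathcal A(g_h)$ contains $l$. So an uncovered point $z\in I$ would satisfy $l<z<r$. For each $j$, both $\mathcal A(g_j)$ and $\mathcal B(g_j)$ would contain an interval missing $z$. The two families cross-intersect, so all their intervals that miss $z$ lie on the same side of $z$. Call it the side of $g_j$.

If $g_j$ is an OR gate, then $\mathcal A(g_{j+1})\subseteq\mathcal A(g_j)$. If it is an AND gate, then $\mathcal B(g_{j+1})\subseteq\mathcal B(g_j)$. So the side is constant along the path. But $g_0$ has the right side and $g_h$ has the left side, a contradiction.

Every interval is therefore a union of at most $d+1$ sets $C(g)$. The number of these sets is at most the number of gates plus $2n$. The Alon–Schieber bound completes the proof. ∎

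## 7. Secure bit-decomposition

Let $p$ be an $\ell$-bit prime. *Bit-decomposition* converts a secret sharing of an element of $\mathbb F_p$ into sharings of its bits. Linear operations are free, and the cost is the number of secure multiplications.

Damgård, Fitzi, Kiltz, Nielsen and Toft [DFKNT] gave an unconditionally secure constant-round protocol of cost $O(\ell\log\ell)$. Toft [To] lowered this to $O(\ell\log^*\ell)$ and to still smaller superlinear bounds. Reistad and Toft [RT] reached linear cost, but gave up perfect privacy.

**Corollary 7.** In the model of [DFKNT], and with the same security, bit-decomposition takes $O(1)$ rounds and $O(\ell)$ multiplications.

**Proof.** We use three facts from [DFKNT], with their conventions on input-independent failures in generating randomness.

- Their protocol consists of two additions of bitwise-shared numbers of at most $\ell+1$ bits, together with constant-round steps of cost $O(\ell)$.
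- All prefix products of $t$ nonzero shared elements take $O(1)$ rounds and cost $O(t)$.
- All prefix ORs of $t$ shared bits take $O(1)$ rounds and cost $O(t)$.

It suffices to run the program of Proposition 6 over $\mathbb F_p$ at cost $O(N)$, where $N=O(\ell)$. We may assume $p>N+1$. Affine forms are free and there are $O(N)$ products, so only the wide ANDs and ORs need attention.

In Stages 2–4, these are obtained from prefix or suffix ORs. The cost is $O(D_k)$ per node in Stage 2, $O(s_{k-1})$ per node in Stage 3, and linear in the number of siblings per node in Stage 4. These are the amounts already counted.

In Stage 1, the OR of $s$ bits is a fixed polynomial $F(z)$ of degree at most $s$, where $z$ is one plus their sum. Note that $z\ne0$. Following Paterson and Stockmeyer [PS], put $t=\lceil\sqrt{s+1}\,\rceil$ and write
$$F(z)=\sum_{j=0}^{t-1}F_j(z)\,z^{tj},\qquad \deg F_j<t.$$
Two prefix-product computations give the required powers of $z$ and of $z^t$. So this OR costs $O(\sqrt s)$, and Stage 1 costs $O(\sum_kN/\sqrt{s_k})=O(N)$ by (1).

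No value is opened outside the cited subprotocols, so security follows by composition as in [DFKNT]. ∎
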